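\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}[1]{\lVert #1\rVert_{\mathrm{TV}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}

\title[Mixing of the weakly asymmetric exclusion process]{Mixing times of the weakly asymmetric exclusion process on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

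\begin{document}

\begin{abstract}
In this paper, we determine the mixing time of the exclusion process on a ring of $N$ sites with positive density and bias $N^{-\alpha}$, for every $\alpha>0$. It has order $N^{3/2+\alpha}$ when $\alpha\le1/2$. When $\alpha>1/2$, there is cutoff at time $\min\{2\alpha-1,1\}N^2\log N/(8\pi^2)$, with a window of order at most $N^2$. For $\alpha<1/2$, we project to two species, pass to a multiline queue, and rotate the ring so that the queue does not wrap. For $\alpha\ge1/2$, we combine the G\"artner transform with a small change of the jump rates.
\end{abstract}

\keywords{exclusion process, weak asymmetry, mixing time, cutoff, multiline queue}
\maketitle

\section{Introduction}\label{sec:intro}

The exclusion process on a ring has the uniform stationary distribution whatever the bias of the particles, but the time needed to reach it depends strongly on the bias. With $k\le N/2$ particles on $N$ sites, Lacoin~\cite{Lac1,Lac2} proved that the symmetric process has cutoff at time $N^2\log k/(8\pi^2)$ as $k\to\infty$. Schmid and Sly~\cite{SS} proved that the totally asymmetric process (TASEP) mixes in time of order $N^2/\sqrt k$ without cutoff, and they record predictions of Lacoin and Peres that every fixed bias behaves likewise. Our aim is to describe the passage from one behaviour to the other, which takes place when the bias tends to zero with $N$.

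This question has been answered for other boundary conditions. Labb\'e and Lacoin~\cite{LL} treated the closed segment, where the process is reversible. Ferrari and Schmid~\cite{FS} found the order $N^{3/2+\alpha}$ for an open segment at the triple point, with bias of order $N^{-\alpha}$ and $\alpha<1/2$. On the ring, the process is not reversible, and the last passage percolation used in~\cite{SS} is not available. The bounds known to us ignore the bias. They are Fill's $O(N^3)$~\cite{Fill} and, at positive density, the bound $O(N^2\log N)$ given by the logarithmic Sobolev inequality~\cite{LY}. Recently, Aggarwal, Corwin and Schmid~\cite{ACS} obtained the periodic KPZ fixed point as the scaling limit of the height function. Such a limit does not by itself give mixing in total variation.

Our starting point is the method by which Pahuja and De Sarkar~\cite{PDS}, following Ayyer and Linusson~\cite{AL}, computed correlations in the continuous multispecies TASEP. They project to a few species, take differences between projections, describe the projected process by the \emph{multiline queues} of Ferrari and Martin~\cite{FM}, and use rotations of the ring together with the simple structure of queues that do not \emph{wrap}. We apply these steps to the process at a finite time. To do so, we regard the dynamics as a random walk on the affine Hecke algebra, as in~\cite{Lam,Buf,BP}. Hecke algebras were used for mixing on a segment by Bufetov and Nejjar~\cite{BN}.

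Let $k$ particles move on $\Z_N$, each jumping to the right at rate $1$ and to the left at rate $q$ whenever the target site is empty. Both $k$ and $q\in[1/2,1)$ depend on $N$, and by particle--hole symmetry we take $k\le N/2$. Put
\[
\gamma=1-q,\qquad \beta=\gamma\sqrt k .
\]
Let $P_t$ be the transition kernel and $\pi$ the uniform distribution. For $\varepsilon\in(0,1)$, let $\tmix(\varepsilon)$ be the first time at which $\max_\eta\TV{P_t(\eta,\cdot)-\pi}\le\varepsilon$. There is \emph{cutoff} if $\tmix(1-\varepsilon)/\tmix(\varepsilon)\to1$ for all $\varepsilon$. We treat large and bounded $\beta$ separately.

\begin{theorem}\label{thm:large}
Suppose that $\beta/\log N\to\infty$. There are constants $c_\varepsilon,C_\varepsilon>0$, depending only on $\varepsilon$, such that for all large $N$,
\[
c_\varepsilon\frac{N^2}{\gamma\sqrt k}\le\tmix(\varepsilon)\le C_\varepsilon\frac{N^2}{\gamma\sqrt k}.
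\]
\end{theorem}

\begin{theorem}\label{thm:small}
Suppose that $k/N$ is bounded away from $0$, and fix $\varepsilon\in(0,1)$.
\begin{enumerate}
\item If $\beta\to0$, then
\[
\tmix(\varepsilon)=\frac{N^2}{4\pi^2}\log\min\{1/\beta,\sqrt k\}+O(N^2).
\]
In particular, there is cutoff.
\item If $\beta$ has a limit in $(0,\infty)$, then $\tmix(\varepsilon)$ has order $N^2$ and there is no cutoff.
\end{enumerate}
\end{theorem}

For $\gamma=N^{-\alpha}$ and positive density, the two theorems cover every $\alpha>0$:
\[
\tmix(\varepsilon)=\begin{cases}
\Theta(N^{3/2+\alpha}), & \text{if } 0<\alpha\le 1/2,\\[2pt]
\frac{2\alpha-1}{8\pi^2}N^2\log N+O(N^2), & \text{if } 1/2<\alpha\le1,\\[2pt]
\frac{1}{8\pi^2}N^2\log N+O(N^2), & \text{if } \alpha\ge1.
\end{cases}
\]
For $1/2<\alpha<1$, the cutoff thus comes strictly earlier than for independent particles, unlike in the general theorem of Hermon, Kozma and Salez~\cite{HKS}. We do not treat the narrow range $1\ll\beta=O(\log N)$, and we do not decide whether there is cutoff in Theorem~\ref{thm:large}.

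Section~\ref{sec:pre} introduces height functions, wiring diagrams and the queues that we need. Theorem~\ref{thm:large} is proved with these tools in Section~\ref{sec:large}. For bounded $\beta$ we use a different argument. Section~\ref{sec:small} estimates the time taken by the height function to flatten, and Section~\ref{sec:cutoff} converts this into a proof of Theorem~\ref{thm:small}.

\section{Preliminaries}\label{sec:pre}

The letters $c,C$ denote positive constants that may change from line to line. They are absolute in Sections~\ref{sec:pre} and~\ref{sec:large}. We write $\osc f=\max f-\min f$.

\subsection{Height functions and the current}
We identify a configuration $\eta$ of $j$ particles, $0<j<N$, with an $N$-periodic subset of $\Z$ and with its indicator. A \emph{height function} of $\eta$ is a map $h\colon\Z\to\Z$ with $h(a-1)-h(a)=\eta(a)$. A jump from $a$ to $a+1$ raises $h$ by one on $a+N\Z$, and the opposite jump lowers it. The function $\tilde h(a)=h(a)+ja/N$ is periodic. We put $W_\eta=\tilde h-\tilde h(0)$ and $\osc\eta=\osc W_\eta\le j$.

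For uniform $\eta$, the sequence $W_\eta(a)/(N-a)$ is a martingale. The maximal inequalities of Doob and Azuma, applied to each half of the ring, give
\begin{equation}\label{eq:osc}
\E(\osc\eta)^2\le Cj,\qquad \PP(\osc\eta\ge K\sqrt N)\le Ce^{-cK^2}.
\end{equation}

In the \emph{basic coupling}, each bond has a rate $1$ clock for right jumps and a rate $q$ clock for left jumps, shared by all copies of the process. This coupling preserves inequalities $h\le h'+n$, $n\in\Z$, between height functions.

Let $Y_t$ be the number of right jumps minus the number of left jumps up to time $t$. In the stationary process, $\E Y_t=NJ_jt$, where
\[
J_j=\gamma\,\frac{j(N-j)}{N(N-1)}.
\]

\begin{theorem}[{\cite{DM}; see also \cite[Equation (71)]{PM}}]\label{thm:DM}
With $j$ particles, $\operatorname{Var}(Y_t)/t$ converges as $t\to\infty$ to
\[
\Delta_j=\frac{2\gamma N}{N-1}\sum_{r=1}^{j}r^2\,\frac{1+q^r}{1-q^r}\binom N{j+r}\binom N{j-r}\binom Nj^{-2}.
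\]
\end{theorem}

\begin{lemma}\label{lem:current}
For the stationary process with $j$ particles and $h_0(0)=0$, and every $b$,
\[
\E|\tilde h_t(b)-J_jt|\le C\sqrt j+\frac CN\sqrt{(\gamma j^{3/2}+j)\,t}.
\]
\end{lemma}
\begin{proof}
The ratio of binomial coefficients above is at most $\prod_{i=1}^r\frac{j-i+1}{j+i}\le e^{-r^2/2j}$, and $\frac{1+q^r}{1-q^r}\le2+\frac2{\gamma r}$. Hence $\Delta_j\le C(\gamma j^{3/2}+j)$.

Let $f(\eta)=\lim_t\E_\eta[Y_t/N-J_jt]$, which exists because the chain is finite and irreducible. Under the basic coupling, $|Y_t-Y_t'|/N\le\osc\eta_0+\osc\eta_0'$. Taking the second copy stationary, we get $|f(\eta)|\le\osc\eta+C\sqrt j$. The process $Y_t/N-J_jt+f(\eta_t)-f(\eta_0)$ is a martingale with stationary increments. Its variance is therefore linear in $t$, and so equals $\Delta_jt/N^2$. Finally, $|\tilde h_t(b)-Y_t/N|\le\osc\eta_0+\osc\eta_t$, and we apply~\eqref{eq:osc}.
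\end{proof}

\subsection{Wiring diagrams}\label{sec:wiring}
A state of the \emph{two-species process} is a pair of configurations $\xi\subset\zeta$, and it evolves by the basic coupling. In decreasing order of priority, a site holds a first class particle (in $\xi$), a second class particle (in $\zeta\setminus\xi$), or a hole.

Let $T_a$ be the kernel that exchanges the contents of sites $a,a+1$ with probability $q$, and otherwise places the higher priority on the right. It acts on height functions and on one- and two-species states, compatibly with the projections to $\xi$ and $\zeta$. In each case the generator is $\sum_{a\in\Z_N}(T_a-1)$. The $T_a$ satisfy the braid relations and $T_a^2=(1-q)T_a+q$, which define the affine Hecke algebra~\cite{Buf,BP}.

An \emph{affine permutation} is a bijection $x$ of $\Z$ that is a product of the maps $s_a$, where $s_a$ exchanges $a+nN$ and $a+1+nN$ for all $n$. Given a reduced word $x=s_{a_\ell}\cdots s_{a_1}$, of length $\ell=\ell(x)$, let $T_x$ apply $T_{a_1},\dots,T_{a_\ell}$ in this order. It does not depend on the reduced word. The relations give
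\begin{equation}\label{eq:hecke}
P_t=\sum_xp_t(x)T_x,
\end{equation}
where $p_t$ is the law of the chain that starts at the identity and moves from $x$ to $s_ax$ at rate $1$ if the length increases, and at rate $q$ otherwise. In particular, $\E\ell(x)\le Nt$. The anti-automorphism $T_a\mapsto T_{-a}$ of the Hecke algebra fixes the generator. This gives the colour--position symmetry (see~\cite{Buf})
\begin{equation}\label{eq:sym}
p_t(x^*)=p_t(x),\qquad\text{where } x^*(i)=1-x^{-1}(1-i).
\end{equation}

We draw a reduced word as a periodic wiring diagram. \emph{Line} $i$ runs from $i$ to $x(i)$ and has \emph{speed} $d(i)=x(i)-i$. Lines $i<l$ cross once if $x(i)>x(l)$, and otherwise not at all. Any sequence of such crossings between adjacent lines can be completed to a reduced word~\cite[Section 8.3]{BB}. The kernel $T_x$ then has the following description. Particles and holes travel along the lines. When a hole on the line coming from the left meets a particle, they \emph{trade} lines with probability $\gamma$. In all other cases both keep their lines. A trade moves the particle to a line with a smaller starting point, a larger endpoint and a larger speed, and it does the opposite to the hole.

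\subsection{Multiline queues}\label{sec:queues}
Let $\mathsf D,\mathsf E,\mathsf A$ be the matrices indexed by $n\ge0$ whose nonzero entries are $\mathsf D_{n,n+1}=1-q^{n+1}$, $\mathsf E_{n+1,n}=1$ and $\mathsf A_{n,n}=q^n$. They satisfy $\mathsf{DE}-q\mathsf{ED}=1-q$, $\mathsf{DA}=q\mathsf{AD}$ and $\mathsf{AE}=q\mathsf{EA}$.

\begin{theorem}[\cite{DJLS,PEM}]\label{thm:trace}
For fixed sizes $|\xi|<|\zeta|$, the stationary probability of $(\xi,\zeta)$ is proportional to $\operatorname{tr}(\mathsf X_1\cdots\mathsf X_N)$, where $\mathsf X_a$ is $1+\mathsf D$, $\mathsf A$ or $1+\mathsf E$ according as $a$ holds a first class particle, a second class particle or a hole.
\end{theorem}

Expanding the trace gives the two-line queue of Martin~\cite{Martin}, whose upper row is the set $U$ in the next lemma. We use it to locate the second class particles.

\begin{lemma}\label{lem:bunch}
A stationary pair $(\xi,\zeta)$ with $s\ge1$ second class particles can be coupled with a uniform set $U$ of size $|\xi|$, independent of $\zeta$, so that the following holds for $X=W_U-W_\zeta$ and every $m\ge1$. With probability at least $1-Nq^m/\gamma$, all $a\in\zeta\setminus\xi$ satisfy $X(a)\le\min X+s+m$.
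\end{lemma}
\begin{proof}
A term of the expanded trace consists of one summand of each $\mathsf X_a$ and of matrix indices $n_0,n_1,\dots,n_N=n_0$. Choose $(\xi,\zeta)$ and a term with probability proportional to its value. Let $U$ consist of the sites of $\xi$ with summand $1$ and the holes with summand $\mathsf E$. Then $n_a-n_{a-1}=\xi(a)-U(a)$, so $|U|=|\xi|$.

The total weight of $(U,\zeta)$ is the trace of a word with a letter $\mathsf E$ for each of the $p$ sites of $U\setminus\zeta$, and a letter $\mathsf S=\mathsf D+\mathsf A$ for each of the $p+s$ sites of $\zeta\setminus U$. We claim that it equals $w=1/(1-q^s)$. For $p=0$ this holds because $\mathsf S$ is triangular. By induction and $\mathsf{SE}=q\mathsf{ES}+1-q$, replacing $\mathsf{ES}$ by $\mathsf{SE}$ multiplies the difference between the trace and $w$ by $q$. Carrying one letter $\mathsf E$ around the cyclic word shows that this difference is zero. Thus $U$ and $\zeta$ are independent and uniform.

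The columns of $\mathsf S$ and $\mathsf E$ sum to $1$. So, given $(U,\zeta)$, site $a$ has summand $\mathsf A$ and $n_a=n$ with probability at most $q^n$. With the stated probability, $n_a\le m$ on all of $\zeta\setminus\xi$. The result follows, since $X(a)-n_a+W_{\zeta\setminus\xi}(a)$ is constant, $n_a\ge0$ and $\osc W_{\zeta\setminus\xi}\le s$.
\end{proof}

We next add a third row to the queue.

\begin{lemma}\label{lem:three}
There is an absolute constant $\kappa\in(0,1)$ with the following property. Let $k\to\infty$, and let $U,\zeta,\zeta'$ be independent uniform sets of sizes $k+O(\sqrt k)$. Put $X=W_U-W_\zeta$ and $X'=W_\zeta-W_{\zeta'}$. For large $N$, with probability at least $0.9$, there is an arc $I$ of $\Z_N$ such that
\[
X>\min X+\kappa\sqrt k\ \text{ on } I,\qquad X'>\min X'+\kappa\sqrt k\ \text{ off } I.
\]
\end{lemma}
\begin{proof}
Scale space by $N$ and height by $\sqrt{k(1-k/N)}\ge\sqrt{k/2}$. Then $W_U,W_\zeta,W_{\zeta'}$ converge to independent Brownian bridges $B_1,B_2,B_3$~\cite[Theorem 24.1]{Bil}. A common minimiser of $B_1-B_2$ and $B_2-B_3$ would also minimise $2B_1-B_2-B_3$, which is independent of $B_2-B_3$. A Brownian bridge has a unique minimiser, uniform on the circle. Hence the minimisers of $B_1-B_2$ and $B_2-B_3$ are almost surely distinct. Take a closed arc that avoids the first and contains the second in its interior. It satisfies both inequalities with some positive margin. The existence of an arc with margin greater than a given number is an open condition in the uniform norm, so the lemma follows from weak convergence.
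\end{proof}

We also need queues on an interval, obtained by cutting the ring.

\begin{defn}\label{def:queue}
Let $A,\eta$ be $k$-subsets of $(a,a+N]$. The \emph{cut queue} $(A,\eta)$ is read from left to right. At a site of $A\setminus\eta$, a customer labelled by that site arrives. At a site of $\eta\setminus A$, a service is offered to the waiting customers, from newest to oldest. Each accepts with probability $\gamma$, and the first to accept leaves. If nobody accepts, the service is \emph{unused}. The \emph{outcome} is the set of unused services together with the set of customers left at the end. The \emph{path} of the queue is $\phi(l)=|A\cap(a,l]|-|\eta\cap(a,l]|$.
\end{defn}

The condition $\phi\ge0$ says that the two-line queue with rows $A$ and $\eta$ has no wrapping in the sense of~\cite{PDS}. For fixed rows, it is achieved by moving the cut to a minimum of $\phi$.

\begin{example}
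Let $N=8$, $A=\{1,4,6,7\}$ and $\eta=\{2,3,5,8\}$. From $a=0$, the path is $1,0,-1,0,-1,0,1,0$. Cutting at $a=3$ and renumbering the sites gives the rows
\[
\begin{array}{cccc}1&3&4&6\\2&5&7&8\end{array}
\]
of a standard Young tableau.
\end{example}

When $q$ is close to $1$, many services are unused even without wrapping. However, the outcome depends only on the part of the queue near the cut.

\begin{lemma}\label{lem:local}
Let $m\ge1$ be an integer, and suppose that $\eta$ and $\eta'$ agree outside $(l_1,l_2]\subset(a,a+N]$. Suppose that the paths of $(A,\eta)$ and $(A,\eta')$ are at least $-4m$ everywhere and at least $7m$ on $[l_1,l_2]$. Then the two outcomes can be coupled to agree with probability at least $1-4Nq^m$.
\end{lemma}
\begin{proof}
The number of waiting customers equals the path plus the number of services unused so far. Run the queues identically up to $l_1$, and call the $6m$ oldest customers then waiting \emph{old}. In $(l_1,l_2]$, the first service to reach an old customer must be refused at least $m$ times. So, except with probability $2Nq^m$, no service there reaches one in either queue. At $l_2$ the queues then have the same length, the same old customers and the same unused services.

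After $l_2$, let customers in the same position of the two queues make the same decisions. The outcomes agree unless a customer who is waiting at $l_2$ and is not old remains in the first queue at the end. Once $5m$ services are unused, at least $m$ customers are always waiting. So, except with probability $Nq^m$, at most $5m$ services are unused in all, and at most $5m$ customers remain. In that case at least $m$ old customers are served after $l_2$, and our customer refuses each of these services. The probability that some customer refuses $m$ offers is at most $Nq^m$.
\end{proof}

\section[Mixing for the case of large beta]{Mixing for the case $\beta\gg\log N$}\label{sec:large}

In this section, $\beta/\log N\to\infty$ and $t=\tau N^2/\beta$ for a fixed $\tau>0$. Note that $q^{\delta\sqrt k}\le e^{-\delta\beta}$ decays faster than any power of $N$, for every $\delta>0$. We first read the height function off the wiring diagram. Let
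\[
r(a,b)=\#\{i\le a: x(i)>b\}.
\]

\begin{lemma}\label{lem:var}
Fix $x$ and $h$, and let $h'$ be obtained from $h$ by $T_x$. Then
\[
h'(b)=\min_{a\in\Z}\{h(a)+r(a,b)\}-\Theta_b,\qquad\text{where }\Theta_b\ge0\text{ and }\E q^{-\Theta_b}\le2\ell(x)+1.
\]
\end{lemma}
\begin{proof}
The difference $h'(b)-h(a)$ is at most the number of particles going from $(-\infty,a]$ to $(b,\infty)$. Each of them ends on a line counted by $r(a,b)$, so $\Theta_b\ge0$.

Let $V(i)=q^{h(i)}-q^{h(i-1)}=\gamma q^{h(i)}\eta(i)$, so that $q^{h(b)}=\sum_{i\le b}V(i)$. Checking the four possible contents of sites $a,a+1$, we find that after $T_a$,
\begin{equation}\label{eq:dual}
\E V'(a)=qV(a+1),\qquad \E V'(a+1)=V(a)+\gamma V(a+1).
\end{equation}
Thus the mean of $V$ evolves like the law of a single particle on $\Z$. Such a particle, started at $i$, ends in $(-\infty,b]$ only if it never rides a line ending in $(b,\infty)$. It must then be passed by all $r(i,b)$ such lines to its left without a trade, which has probability at most $q^{r(i,b)}$. All speeds are at most $\ell=\ell(x)$ in absolute value, so
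\[
\E q^{h'(b)}\le q^{h(b-\ell)}+\sum_{b-\ell<i\le b+\ell}q^{h(i)+r(i,b)} .
\]
Since $r(b-\ell,b)=0$, each of these $2\ell+1$ terms is at most $q^{\min_a\{h(a)+r(a,b)\}}$.
\end{proof}

Now let $x$ have law $p_t$. By Jensen's inequality, $\E\Theta_b\le\gamma^{-1}\log(2Nt+1)=o(\sqrt k)$. Define
\[
F_j(b)=\min_{a\in\Z}\{r(a,b)+j(b-a)/N\}.
\]
If $h$ has $j$ particles and $h(0)=0$, then $|\tilde h'(b)-F_j(b)|\le\osc\tilde h+\Theta_b$. Taking $h$ stationary and using~\eqref{eq:hecke} and Lemma~\ref{lem:current}, we get for large $N$
\begin{equation}\label{eq:F}
\E|F_j(b)-J_jt|\le C\sqrt{(1+\tau)k},\qquad k/2\le j\le3k/2.
\end{equation}

Order the $N$ classes of lines modulo $N$ by speed, $d_1\ge\dots\ge d_N$, breaking ties arbitrarily. Let $\Gamma_j$ be the set of starting points of the first $j$ classes. Fix $\delta\in(0,1)$ and put $m=\lceil\delta\sqrt k\rceil$.

\begin{defn}
We call $x$ \emph{separated} if $d_j-d_{j+m}\ge N$ for each $j$ in the set $\{k-3m,\,k-2m,\,k+m,\,k+2m\}$.
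\end{defn}

Separation is detected by a second difference of three one-species projections.

\begin{lemma}\label{lem:sep}
There is $\tau=\tau(\delta)$ such that, for large $N$, $x$ is separated with probability at least $0.9$.
\end{lemma}
\begin{proof}
Let $a_j$ attain the minimum in $F_j=F_j(0)$. Comparison with $a_j+N$ shows that at least $j$ lines starting in $(a_j,a_j+N]$ end to the right of $0$. Comparison with $a_j-N$ shows that at most $j$ lines starting in $(a_j-N,a_j]$ do so. Hence
\[
d_{j+1}-N<-a_j<d_j+N .
\]
Let $u=\lfloor(m-1)/2\rfloor$. If $d_j-d_{j+m}<N$, then $a_{j+2u}-a_j<3N$. Using $a_j$ and $a_{j+2u}$ as candidates for the minimum in $F_{j+u}$, we obtain
\[
2F_{j+u}-F_j-F_{j+2u}\le u(a_{j+2u}-a_j)/N\le3u.
\]
On the other hand, $(2J_{j+u}-J_j-J_{j+2u})t\ge2u^2\tau/\sqrt k$. For $\tau\ge6/\delta$, Markov's inequality and~\eqref{eq:F} bound the probability of this event by $C\sqrt{1+\tau}/(\delta^2\tau)$. We sum over the four values of $j$ and take $\tau$ large.
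\end{proof}

\begin{lemma}\label{lem:sort}
Fix $x$, and apply $T_x$ to a configuration of $n$ particles. Each of the following conclusions fails with probability at most $Nq^m$.
\begin{enumerate}
\item If $d_j-d_{j+m}\ge N$ and $n\ge j+2m$, the result contains $x(\Gamma_j)$.
\item If $d_{j-m}-d_j\ge N$ and $n\le j-2m$, the result is contained in $x(\Gamma_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, suppose that a hole ends on a line $i\in\Gamma_j$. At least $m$ particles end on lines $l\in(i,i+N)$ outside $\Gamma_{j+m}$, and these lines satisfy $x(l)<x(i)$. The hole started at a site $\le i$, and the particle on line $l$ at a site $\ge l$. So the hole passed each of these particles, and did so while the particle had speed less than $d_j$. A trade with any particle of speed less than $d_j$ would have removed the hole from $\Gamma_j$ for good. A given hole has no trade at its first $m$ such meetings with probability at most $q^m$, and there are at most $N$ holes modulo $N$. The second case follows by exchanging the roles of particles and holes.
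\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We begin with the upper bound. Let $\delta=\kappa/13$, so that $12m\le\kappa\sqrt k$ for large $N$, and let $\tau=\tau(\delta)$. Let $x,y$ be independent with law $p_t$. Apply $T_x$ to two arbitrary configurations $\eta_0,\eta_0'$ of $k$ particles, and call the results $\eta,\eta'$. By~\eqref{eq:hecke},
\begin{equation}\label{eq:twostep}
\TV{P_{2t}(\eta_0,\cdot)-P_{2t}(\eta_0',\cdot)}\le\E\,\TV{T_y(\eta,\cdot)-T_y(\eta',\cdot)}.
\end{equation}

Apply $T_x$ also to an independent stationary two-species state of sizes $k-4m$ and $k+4m$. The result $(\xi,\zeta)$ is stationary. Given this pair, sample $U$ as in Lemma~\ref{lem:bunch}. Next, apply $T_{y^*}$ to an independent uniform set of size $k+4m$, and let $\zeta'$ be the image of the result under $a\mapsto1-a$. By~\eqref{eq:sym}, the sets $U,\zeta,\zeta'$ are independent and uniform.

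The line of $y$ starting at $i$ has the same speed as the line of $y^*$ ending at $1-i$. Therefore Lemmas~\ref{lem:bunch}, \ref{lem:three}, \ref{lem:sep} and~\ref{lem:sort} show that all of the following hold with probability at least $0.7-o(1)$:
\begin{enumerate}
\item both $\eta$ and $\eta'$ lie between $x(\Gamma_{k-2m}(x))\supset\xi$ and $x(\Gamma_{k+2m}(x))\subset\zeta$;
\item $y$ is separated and $\Gamma_{k+2m}(y)\subset\zeta'$;
\item there is an arc $I$, disjoint from $\zeta\setminus\xi$, off which $X'\ge\min X'+12m$.
\end{enumerate}
On this event, $\eta$ and $\eta'$ agree on $I$. Cut the ring at a minimiser $a\in I$ of $X'$. The queue $(\zeta',\zeta)$ then has no wrapping, since its path is $X'(l)-X'(a)$.

Let $A$ consist of the $k$ sites $i\in(a,a+N]$ with the largest values of $y(i)$. As $y$ is separated, a line of this interval outside $\Gamma_{k+2m}(y)$ ends to the left of all its lines in $\Gamma_{k+m}(y)$. Hence $A\subset\zeta'$. Each of $\zeta'\setminus A$, $\zeta\setminus\eta$ and $\zeta\setminus\eta'$ has $4m$ elements, so the paths of $(A,\eta)$ and $(A,\eta')$ are within $4m$ of $X'(l)-X'(a)$. Thus Lemma~\ref{lem:local} applies with $(l_1,l_2]=(a,a+N]\setminus I$.

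Take the lines $l\notin A$ of the interval from left to right, and move each across the lines of $A$ that start to its left. All these pairs cross in $y$, so this is the beginning of a reduced word for $y$. It acts on $\eta$ exactly as the cut queue $(A,\eta)$: customers are holes on lines of $A$, services are particles on other lines, and acceptances are trades. The outcome determines the resulting configuration. Hence $\TV{T_y(\eta,\cdot)-T_y(\eta',\cdot)}\le4Nq^m$ on our event, and~\eqref{eq:twostep} is at most $1/2$ for large $N$. By submultiplicativity~\cite[Section 4.4]{LP}, $\tmix(\varepsilon)\le2t\lceil\log_2(1/\varepsilon)\rceil$.

For the lower bound, fix a large $K$, and put $\tau=K^{-2}$ and $u=\lceil K\sqrt k\rceil$. Let $g(z)=u\operatorname{dist}(z,N\Z)/N$, and start from the height function $h_0(a)=\lfloor g(a)-ka/N\rfloor$. Fix $b$, and set
\[
\psi(a)=r(a,b)+\frac{k(b-a)}N,\qquad
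\mathcal E=\frac{\gamma u^2t}{N(N-1)}+\max_{j\in\{k,k\pm u\}}|F_j(b)-J_jt| .
\]
By~\eqref{eq:F}, $\E\mathcal E\le C\sqrt k$, with $C$ independent of $K$. Let $v=\gamma(N-2k)/(N-1)$. The two inequalities $F_{k\pm u}(b)\le\psi(a)\pm u(b-a)/N$ give
\[
\psi(a)\ge J_kt+\frac uN|a-(b-vt)|-\mathcal E,\qquad\text{while}\qquad\min\psi\le J_kt+\mathcal E .
\]
In particular, a minimiser of $\psi$ is within $2N\mathcal E/u$ of $b-vt$. Since $g$ is $(u/N)$-Lipschitz, it follows that $|\min(g+\psi)-J_kt-g(b-vt)|\le3\mathcal E$. Lemma~\ref{lem:var} now yields
\[
\E|\tilde h_t(b)-J_kt-g(b-vt)|\le C\sqrt k .
\]
Using this with $b-vt$ nearest to $0$ and to $N/2$, we find that $\osc\eta_t\ge u/4$ with probability at least $1-C/K$. By~\eqref{eq:osc}, this event has $\pi$-probability at most $C/K^2$. So $\tmix(\varepsilon)\ge K^{-2}N^2/\beta$ for a suitable $K=K(\varepsilon)$.
\end{proof}

\section[Mixing for bounded beta: Preliminary analysis]{Mixing for the case $\beta=O(1)$: Preliminary analysis}\label{sec:small}

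From now on, $\rho=k/N\ge\rho_0>0$ and $\beta\le B$, and constants may depend on $\rho_0$ and $B$. We use the transform of G\"artner~\cite{Gar},
\[
Z_t(a)=z_0\,e^{\lambda t}q^{\tilde h_t(a)},\qquad\lambda=1+q-q^\rho-q^{1-\rho},
\]
where the normalisation $z_0>0$ is at our disposal. As $q\ge1/2$,
\begin{equation}\label{eq:ratio}
\gamma\osc\eta_t\le\log\frac{\max Z_t}{\min Z_t}\le2\gamma\osc\eta_t .
\end{equation}
Let $G_t$ be the semigroup of the walk on $\Z_N$ that steps left at rate $q^\rho$ and right at rate $q^{1-\rho}$, with generator $\mathcal G$. By~\eqref{eq:dual}, $dZ_t=\mathcal GZ_t\,dt+dM_t$. Here $M(a)$ is a martingale driven by the clocks of bond $a$, whose jumps have size at most $2\gamma Z_{t-}(a)$ and rate at most $1$. The average $\mu_t=N^{-1}\sum_aZ_t(a)$ is a martingale with
\begin{equation}\label{eq:mass}
d\langle\mu\rangle_t\le4\gamma^2N^{-1}\mu_t\max Z_t\,dt .
\end{equation}
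The first Fourier mode of $G_t$ decays in modulus at rate
\[
\lambda_1=(q^\rho+q^{1-\rho})\Big(1-\cos\frac{2\pi}N\Big)=\frac{4\pi^2}{N^2}\big(1+O(\gamma+N^{-2})\big),
\]
and the Fourier expansion gives the standard estimates
\begin{gather}
G_t(a,b)\le C(1+t)^{-1/2}\ \text{ for }t\le N^2,\qquad\osc G_tf\le Ce^{-\lambda_1t}\osc f,\label{eq:heat}\\
\int_0^\infty\sum_b\big(G_t(a,b)-G_t(a',b)\big)^2dt\le C|a-a'|.\label{eq:heat2}
\end{gather}
The first lemma is a moment bound of the kind introduced in~\cite{BG}.

\begin{lemma}\label{lem:noise}
Let $R_t=Z_t-G_tZ_0$, with $Z_0$ deterministic. For $1\le t\le N^2$,
\[
\big\|\max_a|R_t(a)|\big\|_8\le C\beta\,(t/N^2)^{3/16}\max Z_0 .
\]
\end{lemma}
\begin{proof}
We have $R_t(a)=\sum_b\int_0^tG_{t-s}(a,b)\,dM_s(b)$. Let $z=\sup_{s\le t}\max_b\|Z_s(b)\|_8$, which is finite. Kunita's inequality~\cite[Theorem 4.4.23]{App} bounds the eighth moment of a compensated Poisson integral by a constant times the sum of the fourth moment of its predictable bracket and the expected sum of the eighth powers of its jumps. With Minkowski's inequality, this gives for a deterministic kernel $H$
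\[
\Big\|\sum_b\int_0^tH_s(b)\,dM_s(b)\Big\|_8\le C\gamma z\Big[\Big(\int_0^t\sum_bH_s(b)^2ds\Big)^{1/2}+\Big(\int_0^t\sum_bH_s(b)^8ds\Big)^{1/8}\Big].
\]
By~\eqref{eq:heat} and~\eqref{eq:heat2},
\[
\|R_t(a)\|_8\le C\gamma z(1+t)^{1/4},\qquad\|R_t(a)-R_t(a')\|_8\le C\gamma z|a-a'|^{1/2}.
\]
Since $\gamma\sqrt N\le C\beta\le C$, the first bound shows that $\max_b\|Z_s(b)\|_8$ at most doubles over any time interval of length $cN^2$. Hence $z\le C\max Z_0$. By dyadic chaining, the maximum of $|R_t|$ over an arc of $\lceil\sqrt t\rceil$ sites has $L^8$ norm at most $C\gamma zt^{1/4}$. Covering the ring by such arcs costs a factor $C(N/\sqrt t)^{1/8}$.
\end{proof}

The next lemma shows that any initial height function flattens to the scale $1/\gamma$ in a time of order $N^2$. This is the reason why the cutoff time depends on the bias.

\begin{lemma}\label{lem:down}
For all $\varepsilon,s>0$ there is $K$ such that, for large $N$, there is a deterministic time $t_1\le sN^2$ with
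\[
\PP(\max Z_{t_1}\le K\min Z_{t_1})\ge1-\varepsilon
\]
for every initial configuration.
\end{lemma}
\begin{proof}
Normalise $\mu_0=1$, and let $S(t)=\E\max Z_t\le N$. If $s_0\le s/2$ is small, then~\eqref{eq:heat} and Lemma~\ref{lem:noise} give
\[
S(2t)\le CN/\sqrt t+S(t)/2,\qquad1\le t\le s_0N^2 .
\]
By induction over dyadic scales, $S(t)\le CN/\sqrt t$ for $t\le t_0=s_0N^2$. By~\eqref{eq:mass}, the martingale $\mu$ leaves $(1/2,2)$ by time $t_0$ with probability at most $C\gamma^2\sqrt{t_0}\le C\sqrt{s_0}$. Choosing $s_0$ small and then $K_0$ large, we have $\mu_{t_0}\ge1/2$ and $\max Z_{t_0}\le K_0$ with probability at least $1-\varepsilon/3$.

To bound $\min Z$, we adapt Mueller's positivity argument~\cite{Mue}. Let $w=\lceil\theta N\rceil$ with $\theta$ small, and proceed in time steps of length $w^2$. By the local central limit theorem, there are a shift $v$ and an absolute constant $c_1\in(0,1)$ such that $G_{w^2}(a,b)\ge c_1/w$ whenever $b$ is within $2w$ of $a+v$. At time $t_0$, the average of $Z$ over some arc of $w$ sites is at least $1/2$. By Lemma~\ref{lem:noise}, one step later $Z\ge c_1/4$ on an arc of $w$ sites, except with probability $CK_0^8\theta^3$.

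Suppose that $Z\ge z$ on an arc of at least $w$ sites. Replace $h(a)$ by its maximum with $\lfloor n-\rho a\rfloor$, where the real number $n$ is chosen so that the transform of the latter function lies in $[qz,z]$. This gives a height function whose transform is at most $\min\{Z,z\}$ everywhere, and at least $z/2$ on the arc. Apply Lemma~\ref{lem:noise} to it and use the basic coupling. Except with probability $C\theta^3$, one step later $Z\ge c_1z/4$ on an arc that is longer by $w$, or on the whole ring.

After $\lceil1/\theta\rceil$ steps in all, at a time $t_1$, we have $\min Z\ge(c_1/4)^{\lceil1/\theta\rceil}$. For small $\theta$, we have $t_1\le sN^2$, and some step fails with probability at most $\varepsilon/3$. Finally, $S(t_1)\le CS(t_0)$ by Lemma~\ref{lem:noise}, so Markov's inequality bounds $\max Z_{t_1}$.
\end{proof}

When $\beta\to0$, put
\[
\Lambda=\min\{1/\beta,\sqrt k\},\qquad t_*=\frac{N^2}{4\pi^2}\log\Lambda .
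\]
Then $\beta\Lambda=\min\{1,\gamma k\}$, and $e^{\lambda_1t_*}\sim\Lambda$ because $\gamma\log\Lambda\to0$.

\begin{lemma}\label{lem:long}
Let $\beta\to0$. Uniformly in $Z_0$ and in $1\le t\le t_*$,
\[
\E\osc R_t\le C\beta\max Z_0,\qquad\E\max|R_t|=o(1)\max Z_0 .
\]
\end{lemma}
\begin{proof}
Divide $[0,t]$ into $n=\lceil t/N^2\rceil$ equal intervals, and note that $n\beta\to0$. Then $R_t=\sum_{i=1}^nG_{t-it/n}R^{(i)}$, where $R^{(i)}$ is the error made on the $i$th interval. By Lemma~\ref{lem:noise} and induction,
\[
\E\max|R^{(i)}|\le C\beta(1+C\beta)^n\max Z_0\le C\beta\max Z_0 .
\]
Summing gives the second bound. For the first, we use the second estimate in~\eqref{eq:heat} and sum a geometric series.
\end{proof}

\section{Proof of Theorem~\ref{thm:small} and the cutoff transition}\label{sec:cutoff}

\subsection{A coupling with modified rates}
We drive a height function down onto a stationary one, a layer at a time, by slightly increasing its rate of left jumps. This is a discrete form of coupling by change of measure~\cite{ATW}. A different change of the clocks is used in~\cite{SS}.

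Let $h'$ be stationary, and let $Z$ be its transform, normalised by $\mu_0=1$. Let $\sigma$ be the time at which $\mu$ leaves $(1/2,2)$. Start $h^+$ from $h'_0+1$, run it in the basic coupling with $h'$, and let $D_t=\{a\in\Z_N:h_t^+(a)>h_t'(a)\}$. Until time $\sigma$, each bond also has an \emph{extra} clock for left jumps, with a deterministic rate $\chi(t)$. It acts only on $h^+$, and only at bonds in $D_t$. Thus $h'\le h^+\le h'+1$ at all times.

\begin{lemma}\label{lem:layer}
Let $u$ be of order $N^{3/2}$. The rate $\chi$ can be chosen so that $\PP(D_u\ne\emptyset)\to0$ and, for large $N$,
\[
\E\int_0^{u\wedge\sigma}\chi(t)^2|D_t|\,dt\le CN/u .
\]
\end{lemma}
\begin{proof}
Let $\Omega_t=\max Z_t/\min Z_t$. By~\eqref{eq:osc}, \eqref{eq:ratio} and stationarity, $\E\Omega_t^2\le C$. Before time $\sigma$, we have $1/(2\Omega_t)\le Z_t\le2\Omega_t$. Hence $\PP(\sigma\le u)\le C\gamma^2u/N\to0$ by~\eqref{eq:mass}.

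Call $a$ a \emph{peak} if $\eta^+(a)=0$ and $\eta^+(a+1)=1$. Let $\mathcal A_t=N^{-1}\sum_{a\in D_t}Z_t(a)$, and let $\Pi_t$ be the same expression summed over the peaks in $D_t$. Since $\gamma\mathcal A_t$ is the difference between the average transforms of $h'$ and $h^+$, the process $\mathcal A_t+\int_0^{t\wedge\sigma}\chi(r)\Pi_r\,dr$ is a martingale. So $y(t)=\E[\mathcal A_t;t<\sigma]$ satisfies $y(0)=1$ and
\begin{equation}\label{eq:y}
y(t)\le y(s)-\int_s^t\chi(r)\,\E[\Pi_r;r<\sigma]\,dr,\qquad s\le t.
\end{equation}

We assign a peak $a^*$ to each $a\in D_t$. If $\eta^+(a+1)=0$, take the first peak to the right of $a$. Otherwise, take the first peak weakly to its left. Between $a$ and $a^*$, the configuration $\eta^+$ is empty in the first case and full in the second. So $h^+-h'$ cannot decrease on the way from $a$ to $a^*$. As it is at most $1$, we see that $a^*\in D_t$ and that $\eta'$ is also empty or full there. By stationarity, the probability that $a\in D_t$ and $|a-a^*|>L$ is at most $2(1-\rho_0)^L$. If $|a-a^*|\le L=O(\log N)$, then $Z_t(a)\le2Z_t(a^*)$ for large $N$. The Cauchy--Schwarz inequality now gives, for integers $1\le L=O(\log N)$,
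\begin{equation}\label{eq:peaks}
y(t)\le6L\,\E[\Pi_t;t<\sigma]+Ce^{-cL}.
\end{equation}

Use consecutive phases $0\le i<\lceil\log_2N\rceil$, of lengths $u_i=2^{-i-1}u$. Choose $L_i\le C(i+1)$ so that the last term of~\eqref{eq:peaks} is at most $8^{-i-1}/2$. Put $\chi=96L_i/u_i$ in phase $i$, and $\chi=0$ after the last phase. If $y>8^{-i-1}$ throughout phase $i$, then by~\eqref{eq:y} and~\eqref{eq:peaks} it drops by at least $8^{-i}$ during that phase. By induction, $y\le8^{-i}$ from the start of phase $i$ onwards, and $y(u)\le N^{-3}$.

Before time $\sigma$, we have $|D_t|/N\le\min\{1,2\Omega_t\mathcal A_t\}\le(2\Omega_t\mathcal A_t)^{1/2}$. Therefore $\E[|D_t|;t<\sigma]\le CN\sqrt{y(t)}$. At $t=u$, this proves the first claim. It also bounds the expected integral by
\[
\frac{CN}u\sum_{i\ge0}(i+1)^2\,2^i\,8^{-i/2}\le\frac{CN}u.\qedhere
\]
\end{proof}

Let $\Ent(\nu\mid\nu')$ denote the relative entropy of $\nu$ with respect to $\nu'$.

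\begin{proposition}\label{prop:entropy}
Fix $K\ge1$ and $s>0$. For large $N$ and every $\eta$ with $\osc\eta\le K\sqrt N$, there is a probability measure $\nu$ such that
\[
\TV{\nu-\pi}\le C/K^2,\qquad\Ent\big(\nu\mid P_{sN^2}(\eta,\cdot)\big)\le CK^2/s .
\]
\end{proposition}
\begin{proof}
Let $h_0$ be a height function of $\eta$, let $h'$ be stationary, and put $n=\lceil2K\sqrt N\rceil$. By~\eqref{eq:osc}, except with probability $C/K^2$ we can add an integer to $h'_0$ so that $h'_0\le h_0\le h'_0+n$. In that case set a counter $j=n$, and otherwise set $j=0$.

Divide $[0,sN^2]$ into $2n$ stages of length $u=sN^2/(2n)$. In each stage, restart the construction of Lemma~\ref{lem:layer} from the current $h'$. Call the stage \emph{successful} if $D$ is empty at its end, and in that case decrease $j$ by one if it is positive. The function $h$ follows the ordinary clocks. While $j\ge1$, it also follows the extra clocks at the bonds where $h=h'+j$.

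Consider a stage that starts with $h'\le h\le h'+j$ and $j\ge1$. We claim that
\[
h'\le h\le h^++j-1
\]
throughout. The ordinary clocks preserve both inequalities, and the extra clocks preserve the first. If an extra clock lowers $h^+$ at a bond where the second is an equality, then $h=h'+j$ there and $h$ has a peak there too, so $h$ is lowered as well. This proves the claim. It follows that $h=h'$ after $n$ successful stages. The expected number of unsuccessful stages is $o(n)$, so the law $\nu$ of the final configuration of $h$ satisfies the first bound.

The rates of $h$ differ from those of the exclusion process only at bonds in $D_t$, where $q$ may be replaced by $q+\chi$. Such a bond contributes relative entropy at rate $(q+\chi)\log(1+\chi/q)-\chi\le\chi^2$, by Girsanov's formula. This expression is convex in $\chi$, so passing to the filtration of $h$ alone does not increase its mean. By Lemma~\ref{lem:layer}, the relative entropy of the trajectory of $h$, and hence that of $\nu$, is at most $2n\cdot CN/u\le CK^2/s$.
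\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:small}]
Apply Proposition~\ref{prop:entropy} and Pinsker's inequality, first increasing $K$ and then $s$. We find that for all $K$ and $\varepsilon$ there is $s$ such that, for large $N$,
\begin{equation}\label{eq:finish}
\osc\eta\le K\sqrt N\quad\Longrightarrow\quad\TV{P_{sN^2}(\eta,\cdot)-\pi}\le\varepsilon/3 .
\end{equation}

First let $\beta\to0$. By Lemma~\ref{lem:down}, at a time $t_1\le N^2$ we can normalise so that $\min Z=1$ and $\max Z\le K$, except with probability $\varepsilon/3$. Since $\osc\eta\le k$, inequality~\eqref{eq:ratio} then gives $\osc Z\le K\min\{1,2\gamma k\}\le2K\beta\Lambda$. Run the process for a further time $t_*$. By~\eqref{eq:heat} and Lemma~\ref{lem:long}, there is $K'$ such that $\osc Z\le K'\beta$ and $\min Z\ge1/2$ at the end, except with probability $\varepsilon/3$. Then $\osc\eta\le2K'\sqrt k$ by~\eqref{eq:ratio}, and~\eqref{eq:finish} gives $\tmix(\varepsilon)\le t_*+O(N^2)$.

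For the lower bound, start from
\begin{equation}\label{eq:cos}
h_0(a)=\lfloor H\cos(2\pi a/N)-\rho a\rfloor,
\end{equation}
which is a height function whenever $0\le H\le k/10$. Take $H=\min\{k,1/\gamma\}/10$ and $z_0=1$. Then $\max Z_0\le C$. Since $H\to\infty$ and $\gamma H\le1/10$, the Fourier coefficient $N^{-1}\sum_aZ_0(a)e^{2\pi ia/N}$ has modulus at least $c\gamma H\ge c\beta\Lambda$. The oscillation of a function is at least the modulus of this coefficient. So, for fixed $s>0$ and $t=t_*-sN^2$,
\[
\osc G_tZ_0\ge c\beta\Lambda e^{-\lambda_1t}\ge ce^s\beta .
\]
By Lemma~\ref{lem:long} and~\eqref{eq:ratio}, $\osc\eta_t\ge ce^s\sqrt k$ with probability at least $1-Ce^{-s}-o(1)$. Comparing with~\eqref{eq:osc} and taking $s$ large proves the first statement.

Now let $\beta$ have a positive limit, so that $1/\gamma$ has order $\sqrt N$. Lemma~\ref{lem:down}, \eqref{eq:ratio} and~\eqref{eq:finish} give $\tmix(\varepsilon)=O(N^2)$. For the lower bound, take $H=K/\gamma$ in~\eqref{eq:cos} with $K$ large, and normalise $\max Z_0=1$. As a function of $a/N$, $Z_0$ converges uniformly to a continuous function with minimum $e^{-2K}$. Let $t=\theta N^2$, with $\theta=\theta(K)$ small. Then $G_tZ_0$ is within $e^{-2K}$ of a translate of $Z_0$. By Lemma~\ref{lem:noise}, $\max|R_t|\le e^{-2K}$ with probability at least $1-1/K$. On this event $\max Z_t/\min Z_t\ge e^K$, so $\osc\eta_t\ge K\sqrt k/(2\beta)$. By~\eqref{eq:osc}, $\tmix(\varepsilon)\ge\theta N^2$ for large $K$.

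It remains to exclude cutoff. Fix any $s>0$, and take $K$ so large that $\TV{\nu-\pi}\le1/4$ in Proposition~\ref{prop:entropy}. By Lemma~\ref{lem:down}, we may also assume that $\osc\eta_{t_1}\le K\sqrt N$ with probability at least $1/2$, for some $t_1\le sN^2$ and every start. Let $\pi(E)\ge3/4$, so that $\nu(E)\ge1/2$. The inequality
\[
\Ent(\nu\mid\nu')\ge\nu(E)\log\frac1{\nu'(E)}-\log2
\]
shows that $P_{t_1+sN^2}(\eta_0,E)\ge c(s)>0$ for all $\eta_0$. Hence $\tmix(1-\varepsilon)\le2sN^2$ for $\varepsilon=\min\{c(s),1/4\}$. But $\tmix(\varepsilon)\ge\tmix(1/4)\ge cN^2$, with $c$ independent of $s$. Taking $s$ small shows that there is no cutoff.
\end{proof}

\begin{remark}
The hypothesis $\beta\gg\log N$ is needed in Section~\ref{sec:large} to control $\Theta_b$ and the error terms $Nq^m$, while the constants of Section~\ref{sec:small} grow with $\beta$. This is why the range $1\ll\beta=O(\log N)$ escapes both arguments. The orders in our two theorems are given by one formula, which we expect to hold in that range as well.
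\end{remark}

\begin{conj}
Uniformly in $q\in[0,1]$ and $1\le k\le N/2$, the time $\tmix(1/4)$ has order
\[
N^2\log\Big(1+\frac{\sqrt k}{1+\gamma k}\Big),
\]
and there is cutoff if and only if $\sqrt k/(1+\gamma k)\to\infty$.
\end{conj}

\end{document}
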